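\documentclass[a4paper]{amsart}

\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\title[Non-contractible trajectories on the standard torus]{Non-contractible Hamiltonian periodic trajectories on the standard symplectic torus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{step}{Step}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\Rot}{\operatorname{Rot}}
\newcommand{\Ann}{\operatorname{Ann}}
\newcommand{\Sp}{\operatorname{Sp}}

\begin{document}

\maketitle

\begin{abstract}
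Kawasaki and Orita found non-contractible periodic trajectories for compactly supported Hamiltonians on the product of an annulus with a torus. We study the closed torus $\T^{2n}$, where no boundary condition is available. We prove that a Hamiltonian diffeomorphism of the standard torus has infinitely many non-contractible periodic trajectories if its spectral norm grows linearly and its rotation set is isotropic, or close to isotropic in a precise sense. This fails for irrational linear symplectic forms. As applications, we prove the Weinstein conjecture for stable hypersurfaces in $\T^{2n}$ with isotropic asymptotic cycles, and a Poincar\'e--Birkhoff type theorem for $C^0$-perturbations of an arbitrary non-constant function of the momenta.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $\T^n=\R^n/\Z^n$, and equip $\T^{2n}=\T^n\times\T^n$ with coordinates $(p,q)$ and the form $\omega=\sum dp_i\wedge dq_i$. Let $\varphi$ be the time-one map of a smooth Hamiltonian $H\colon S^1\times\T^{2n}\to\R$, and let $\tilde\varphi$ be the lift to $\R^{2n}$ given by the isotopy. If $\tilde\varphi^k(x)=x+\alpha$ with $\alpha\in\Z^{2n}$, then $x$ lies on a periodic trajectory with \emph{rotation vector} $\alpha/k$. This trajectory is non-contractible exactly when $\alpha\neq0$.

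We say that $\varphi$ \emph{twists} if there are $\alpha\in\Z^{2n}\setminus\{0\}$ and $\varepsilon>0$ such that $s\alpha$ is the rotation vector of a periodic trajectory for every rational $s\in(0,\varepsilon)$. Such a map has infinitely many distinct non-contractible periodic trajectories.

We attach two numbers to $\varphi$. The first is the asymptotic spectral norm
\[
	\bar\gamma(\varphi)=\lim_{k\to\infty}\gamma(\varphi^k)/k,
\]
where $\gamma$ is recalled in Subsection \ref{sub:norm}. For the second, let $\Rot(\varphi)\subset\R^{2n}$ be the \emph{rotation set}. It consists of the vectors $\int(\tilde\varphi-\mathrm{id})\,d\mu$, where $\mu$ runs over the invariant probability measures. We put
\[
	\sigma(\varphi)=\max\{\,\omega(\rho,\rho')\mid\rho,\rho'\in\Rot(\varphi)\,\}.
\]
Thus $\sigma(\varphi)=0$ if and only if $\Rot(\varphi)$ spans an isotropic subspace. The following theorem is the main result.

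\begin{theorem}\label{thm:main}
For every $n\geq1$ there is a constant $C_n$ such that every Hamiltonian diffeomorphism $\varphi$ of $(\T^{2n},\omega)$ with
\[
	\bar\gamma(\varphi)^2>C_n\,\sigma(\varphi)
\]
twists. In particular, if $\bar\gamma(\varphi)>0$ and $\Rot(\varphi)$ spans an isotropic subspace, rational or not, then $\varphi$ has infinitely many non-contractible periodic trajectories.
\end{theorem}

No convexity or non-degeneracy is assumed. The theorem depends on the arithmetic of $\omega$. Indeed, replace the $p$-torus by $\R^n/\Gamma$, where the dual lattice of $\Gamma$ contains a vector $\xi$ which is not a multiple of an integer vector. Then $H=\cos(2\pi\xi\cdot p)$ has $\bar\gamma>0$, its rotation set is a segment, and all its periodic trajectories are constant. Irrational linear flows of this kind underlie the examples of Zehnder \cite{Ze} and Herman \cite{He}. Theorem \ref{thm:main} shows that on the standard torus no map with $\bar\gamma>0$ and a one-dimensional rotation set behaves in this way. The functions $\cos(2\pi\xi\cdot p)$ with $\xi\in\Z^n$ also show that, for $n\geq2$, the class $\alpha$ cannot be chosen in advance.

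The first consequence is a counterpart, for the closed torus, of the existence theorem of Kawasaki and Orita \cite[Theorem 1.1]{KO}. The condition of compact support is replaced by an upper bound on a second Lagrangian torus.

\begin{corollary}\label{cor:lag}
Let $L,L'\subset\T^{2n}$ be affine Lagrangian subtori. If
\[
	\inf_{S^1\times L}H-\sup_{S^1\times L'}H>\sqrt{C_n\,\sigma(\varphi)},
\]
then $\varphi$ twists.
\end{corollary}

The second concerns hypersurfaces. An \emph{asymptotic cycle} of a closed hypersurface is the rotation vector of an invariant probability measure of its characteristic flow.

\begin{corollary}\label{cor:hyp}
Let $\Sigma\times(-1,1)\subset\T^{2n}$ be a tubular neighborhood of a closed hypersurface $\Sigma$. Suppose that the asymptotic cycles of the slices $\Sigma\times\{s\}$ all lie in one isotropic subspace. Then $\Sigma\times\{s\}$ carries a closed characteristic for a dense set of $s$.

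In particular, a stable hypersurface, for instance one of contact type, carries a closed characteristic unless it has asymptotic cycles $\rho,\rho'$ with $\omega(\rho,\rho')\neq0$.
\end{corollary}

We deduce Theorem \ref{thm:main} from a criterion which involves only the time-one map. Put $L_p=\{p\}\times\T^n$. Let $c_-(p)\leq c_+(p)$ be the smallest and the largest spectral invariant of $H$ with respect to $L_p$ (Subsection \ref{sub:norm}). We write $\osc h=\max h-\min h$.

\begin{theorem}\label{thm:criterion}
Suppose that there are a continuous function $h\colon\T^n\to\R$ and a number $\delta\geq0$ such that
\[
	h\leq c_-\leq c_+\leq h+\delta\qquad\text{and}\qquad\osc h>n\delta .
\]
Then $\varphi$ twists.
\end{theorem}

\begin{corollary}\label{cor:near}
Let $h\colon\T^n\to\R$ be continuous. If $\max\lvert H(t,p,q)-h(p)\rvert<(\osc h)/2n$, then $\varphi$ twists.
\end{corollary}

The size of the perturbation allowed here depends on $h$ only through its oscillation.

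Non-contractible trajectories of Hamiltonians which separate Lagrangian tori were first found by Gatien and Lalonde \cite{GL}. Biran, Polterovich and Salamon \cite{BPS}, Kawasaki \cite{Ka}, Kawasaki and Orita \cite{KO} and Xue \cite{Xu} worked on open manifolds, and Ishiguro \cite{Is} treated surfaces. On closed manifolds Polterovich \cite{Po} obtained invariant measures with non-zero rotation vector, and asked when closed orbits exist as well. The theorems of Orita \cite{Or}, Sugimoto \cite{Su} and Bai, Shelukhin, Wilkins and Xu \cite{BSWX} produce infinitely many non-contractible trajectories from a given one. Our problem is to find the first one. For $n=1$, rotation vectors and periodic points are related by the work of Franks \cite{Fr} and of Le Calvez and Tal \cite{LT}, which uses the topology of surfaces.

One would like to remove $\sigma$ from the statement.

\begin{conjecture}\label{conj}
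Every Hamiltonian diffeomorphism of $(\T^{2n},\omega)$ with $\bar\gamma>0$ twists.
\end{conjecture}

For $n=1$ this follows from Theorem \ref{thm:main} and \cite{Fr}, because $\sigma>0$ then forces the convex set $\Rot(\varphi)\ni0$ to have interior. For $n\geq2$ we do not prove the conjecture: the case $0<\bar\gamma^2\leq C_n\sigma$ remains. Nor do we decide whether the Hofer--Zehnder capacity \cite{HZ} of the standard torus is finite.

The proof uses one deep result, the bound on the spectral norm in $T^*\T^n$ conjectured by Viterbo and proved by Shelukhin (Theorem \ref{thm:viterbo}). Several other ideas are borrowed. The grids in Proposition \ref{prop:iterate} come from Viterbo's symplectic homogenization \cite{Vi2}. Proposition \ref{prop:compare} is a finite-dimensional version of the interleaving argument of Kislev and Shelukhin \cite{KS}. The use of valuations in Proposition \ref{prop:link} follows Bieri and Strebel \cite{BS}. Lemma \ref{lem:siegel} is a form of Siegel's reduction theory.

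Section \ref{sec:gf} collects what we need about generating families. In Section \ref{sec:comp} we compare the iterates of $\varphi$ with an integrable system and prove Theorem \ref{thm:criterion}. Theorem \ref{thm:main} and the corollaries are proved in Section \ref{sec:rot}.

\section{Generating families}\label{sec:gf}

All homology and cohomology groups are singular, with coefficients in $\F_2=\Z/2\Z$. Our sign convention is $\dot q=\partial_pH$, $\dot p=-\partial_qH$.

\subsection{Composition}

Let $B$ be a closed connected manifold and $E$ a finite-dimensional vector space. A smooth function $G\colon B\times E\to\R$ is \emph{quadratic at infinity} if
\[
	G(x,\xi)=\mathcal Q(\xi)+g(x,\xi),
\]
where $\mathcal Q$ is a non-degenerate quadratic form and $g$ is bounded together with its first derivatives.

Such a function on $\T^{2n}\times E$ is a \emph{generating family} for a Hamiltonian diffeomorphism $\psi$ if $\partial_\xi G$ is transverse to zero and its zero set parametrizes the graph of $\tilde\psi$ by
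\begin{equation}\label{eq:gen}
	\tilde\psi(p+\partial_qG,\;q)=(p,\;q+\partial_pG).
\end{equation}
Hence, for $\ell\in\Z^n$, the critical points of $G-\ell\cdot p$ on $\R^n\times\T^n\times E$ give points $x$ with $\tilde\psi(x)=x+(0,\ell)$.

The flow of $H$ over a short interval $[t_0,t_0+\tau]$ has a generating family with $E=0$. It is the solution of $\partial_tG=H(t,p,q+\partial_pG)$ which vanishes at $t=t_0$, so that
\begin{equation}\label{eq:short}
	G=\int_{t_0}^{t_0+\tau}H_t\,dt+O(\tau^2)
\end{equation}
uniformly.

Let $G_1,\dots,G_r$ generate $\psi_1,\dots,\psi_r$. Their \emph{composite} is
\begin{equation}\label{eq:comp}
	G(p,q;u,v,\xi_1,\dots,\xi_r)=\sum_{i=1}^rG_i(p+u_i,\;q+v_1+\dots+v_{i-1},\;\xi_i)-\sum_{i=1}^{r-1}u_i\cdot v_i,
\end{equation}
where $u_i,v_i\in\R^n$ for $i<r$ and $u_r=0$. Differentiation shows that it generates $\psi_r\circ\dots\circ\psi_1$; this is Chaperon's construction \cite{Ch}. In particular every Hamiltonian diffeomorphism has a generating family. If $G$ generates $\psi$, we write $G^{(r)}$ for the composite of $r$ copies of $G$. It generates $\psi^r$.

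\subsection{Spectral inequalities}

Let $G=\mathcal Q+g$ be quadratic at infinity over $B$. Choose a $\mathcal Q$-orthogonal splitting $E=E^+\oplus E^-$ and a Euclidean norm such that $\mathcal Q=\lvert\xi^+\rvert^2-\lvert\xi^-\rvert^2$. We call $R>0$ \emph{large} if $R\geq\sup\lvert\nabla_\xi g\rvert$, and we put
\[
	N_R=\{\lvert\xi^-\rvert>R\}\subset B\times E .
\]

\begin{lemma}\label{lem:tube}
For large $R$ and every continuous $h\colon B\to\R$, the inclusion of $\{G<h\}$ in $N_R\cup\{G<h\}$ is a homology isomorphism.
\end{lemma}

\begin{proof}
The flow $(\xi^+,\xi^-)\mapsto(\xi^+,e^s\xi^-)$, $s\geq0$, preserves $N_R$. On $N_R$ the derivative of $G$ along it is at most $-\lvert\xi^-\rvert^2$. So the pair $(N_R,N_R\cap\{G<h\})$ has zero homology, and the lemma follows by excision.
\end{proof}

If $C\geq R^2+\sup\lvert g\rvert$, then $\{G<-C\}\subset N_R$. By Lemma \ref{lem:tube},
\[
	H^d(B\times E,\{G<-C\})\cong H^d(B\times E,N_R)\cong\F_2,\qquad d=\dim E^- .
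\]
We call the non-zero element the \emph{Thom class}.

\begin{definition}
For a continuous function $h$ on $B$, we write $G\succeq h$ if the Thom class lifts to $H^d(B\times E,\{G<h\})$, where $C$ is taken so large that $-C\leq h$. We write $G\preceq h$ if $-G\succeq-h$. We put
\[
	c_-(G)=\sup\{\,a\in\R\mid G\succeq a\,\},\qquad c_+(G)=\inf\{\,a\in\R\mid G\preceq a\,\}.
\]
\end{definition}

By Lemma \ref{lem:tube}, the relation $G\succeq h$ holds if and only if the Thom class of $(B\times E,N_R)$ lifts to
\[
	H^d\bigl(B\times E,\;N_R\cup\{G<h\}\bigr).
\]
Here any splitting and any large $R$ may be used. The relation is preserved when $h$ is decreased, and under restriction to a closed connected submanifold of $B$. If $E=0$, it simply means $G\geq h$.

The numbers $c_\pm(G)$ are Viterbo's invariants of the unit and of the top class \cite{Vi1}. They are critical values of $G$, they are $1$-Lipschitz with respect to the sup norm of $g$, and they satisfy
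\[
	-\sup\lvert g\rvert\leq c_-(G)\leq c_+(G)\leq\sup\lvert g\rvert .
\]

\subsection{Spectral norms}\label{sub:norm}

Suppose that $G$ generates a Lagrangian submanifold $L\subset T^*B$ which is Hamiltonian isotopic to the zero section. By the uniqueness theorem of Viterbo and Th\'eret \cite{Vi1,Th}, the number
\[
	\gamma(L)=c_+(G)-c_-(G)
\]
depends only on $L$. It agrees with the corresponding invariant in Floer homology \cite{MO}.

\begin{theorem}[{\cite{Sh}; see also \cite{GV}}]\label{thm:viterbo}
There is a constant $V_n$ such that $\gamma(L)\leq V_nD$ for every closed Lagrangian submanifold $L\subset T^*\T^n$ which is Hamiltonian isotopic to the zero section and contained in $\{\lvert p\rvert_\infty\leq D\}$.
\end{theorem}

Now let $G$ be a generating family for $\psi$. By \eqref{eq:gen} it generates a copy of the graph of $\psi$ in $T^*\T^{2n}$, and we put
\[
	\gamma(\psi)=c_+(G)-c_-(G).
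\]
This is the spectral norm of Schwarz \cite{Sc}. It is subadditive, continuous along Hamiltonian isotopies, and invariant under conjugation by symplectomorphisms.

For $p\in\T^n$ let $G_p$ be the restriction of $G$ to $L_p\times E$, and put
\[
	c_\pm(p)=c_\pm(G_p).
\]
These are continuous functions of $p$. Another choice of $G$ adds the same constant to both, which does not affect Theorem \ref{thm:criterion}. By \eqref{eq:gen}, $G_p$ generates the Lagrangian submanifold of $T^*\T^n$ obtained by translating $\tilde\psi^{-1}(L_p)$ by $-p$. Therefore Theorem \ref{thm:viterbo} gives
\begin{equation}\label{eq:displacement}
	c_+(p)-c_-(p)\leq V_n\max_{x\in\R^{2n}}\bigl\lvert\mathrm{pr}\bigl(\tilde\psi(x)-x\bigr)\bigr\rvert_\infty,
	\qquad\mathrm{pr}(p,q)=p .
\end{equation}

\section{Computation}\label{sec:comp}

Functions on $\T^n$ are regarded as functions of $p$ on $\T^{2n}$, and also as periodic functions on $\R^n$.

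\subsection{Iteration}

\begin{lemma}\label{lem:comp}
Let $G$ be the composite of $G_1,\dots,G_r$, and let $h_1,\dots,h_r$ be continuous functions on $\T^n$. If $G_i\succeq h_i$ for all $i$, then $G\succeq\sum h_i-\eta$ for every $\eta>0$. Likewise, if $G_i\preceq h_i$ for all $i$, then $G\preceq\sum h_i+\eta$.
\end{lemma}

\begin{proof}
For $\kappa>0$ the subspaces $\{u=-\kappa v\}$ and $\{u=\kappa v\}$ form an orthogonal splitting of the form $-u\cdot v$. On the first one the form equals $\lvert u\rvert^2/\kappa$. Since the $h_i$ are bounded and uniformly continuous, we can choose $\kappa$ so small that
\[
	\sum_ih_i(p+u_i)+\lvert u\rvert^2/\kappa\geq\sum_ih_i(p)-\eta\qquad\text{for all }p,u .
\]
For each $i$ take a lift of the Thom class of $G_i$ relative to $N_R\cup\{G_i<h_i\}$. Pull it back by the map formed by the arguments of $G_i$ in \eqref{eq:comp}. Multiply these $r$ classes and the Thom class relative to $\{u\neq-\kappa v\}$. The product is a class relative to the complement of the closed set
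\[
	Z=\{\,u=-\kappa v,\ \ \lvert\xi_i^-\rvert\leq R\ \text{ and }\ G_i\geq h_i(p+u_i)\ \text{ for all }i\,\},
\]
and it lifts the Thom class of $G$. On $Z$ we have $G\geq\sum h_i(p)-\eta$. This proves the first assertion. For the second, apply the same argument to $-G$ and $\{u=\kappa v\}$.
\end{proof}

The inequalities $G_p\succeq c_-(p)-\eta$ hold for each $p$ separately. They need not fit together over $\T^n$, but they do so after iteration.

\begin{proposition}\label{prop:iterate}
Let $G$ be a generating family, with associated functions $c_\pm\colon\T^n\to\R$. For every $\eta>0$ and all sufficiently large $r$,
\[
	G^{(r)}\succeq r(c_--\eta)\qquad\text{and}\qquad G^{(r)}\preceq r(c_++\eta).
\]
\end{proposition}

\begin{proof}
We prove the first relation; the second is obtained from $-G$ in the same way. Let $0<\varepsilon<1/3$ with $4\varepsilon\leq\eta$. Fix a large $R$ and put $C=R^2+\sup\lvert g\rvert+1$. Choose an integer $M\geq2$ such that
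\[
	\sup\lvert G_p-G_{p'}\rvert<\varepsilon\qquad\text{whenever }\lvert p-p'\rvert_\infty\leq1/M .
\]
For $i=1,\dots,r$ consider the grid
\[
	W_i=\Bigl\{\,p\in\T^n\Bigm| p_s\in\tfrac1M\Z+\tfrac{i}{rM}\ \text{ for some }s\,\Bigr\}.
\]
Choose a continuous function $\chi_i\colon\T^n\to[0,1]$ which vanishes on $W_i$ and equals $1$ at all points whose distance from $W_i$ is at least $1/(3rM)$. Put
\[
	h_i=-C+\chi_i\,(c_--3\varepsilon+C)\leq c_--3\varepsilon .
\]

We claim that $G\succeq h_i$. By the exact sequence of a triple, it suffices to show that the Thom class restricts to zero on the pair
\[
	\bigl(N_R\cup\{G<h_i\},\;N_R\bigr).
\]
Over $W_i$ the set $\{G<h_i\}$ is contained in $N_R$. By excision, the cohomology of the pair is therefore the product of the cohomology groups of its parts over the open cubes $O$ which form $\T^n\setminus W_i$. Fix such a cube and a point $p_0\in O$. The projection $(p,q,\xi)\mapsto(q,\xi)$ maps the part of the pair over $O$ into
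\[
	\bigl(N_R\cup\{G_{p_0}<c_-(p_0)-\varepsilon\},\;N_R\bigr).
\]
The Thom class is pulled back by this projection, and it vanishes on the last pair by the definition of $c_-(p_0)$. This proves the claim.

For a given $p$, each coordinate $p_s$ is within $1/(3rM)$ of $\frac1M\Z+\frac i{rM}$ for at most one $i$. Hence $\chi_i(p)\neq1$ for at most $n$ indices, and
\[
	\sum_{i=1}^rh_i\geq r(c_--3\varepsilon)-2nC .
\]
Lemma \ref{lem:comp} now gives $G^{(r)}\succeq r(c_--4\varepsilon)$ as soon as $r\varepsilon>2nC$.
\end{proof}

\subsection{Comparison with integrable systems}

\begin{proposition}\label{prop:compare}
Let $G$ be a generating family, and let $h_-\leq h_+$ be continuous functions on $\T^n$ with $G\succeq h_-$ and $G\preceq h_+$. Let $\ell\in\Z^n$ and define $f_\pm=h_\pm-\ell\cdot p$ on $\R^n$. If the map
\[
	H_*(\R^n,\{f_->a\})\longrightarrow H_*(\R^n,\{f_+>a\})
\]
is non-zero for some $a\in\R$, then $S=G-\ell\cdot p$ has a critical point on $X=\R^n\times\T^n\times E$.
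\end{proposition}

\begin{proof}
Suppose that $S$ has no critical point. Its gradient is periodic in $p$, and its norm tends to infinity with $\xi$. So $\lvert\nabla S\rvert$ is bounded away from zero. The flow of $\nabla S/\lvert\nabla S\rvert^2$ is then complete and raises $S$ at unit speed. Hence
\begin{equation}\label{eq:vanish}
	H_*(X,\{S>a\})=0 .
\end{equation}

Fix a splitting of $E$ and a large $R$, and consider the open subsets
\[
	O_-=\{\lvert\xi^-\rvert>R\}\cup\{G<h_-\},\qquad O_+=\{\lvert\xi^+\rvert>R\}\cup\{G>h_+\}
\]
of $X$. By hypothesis, the Thom classes of $G$ and $-G$ have lifts
\[
	\theta_-\in H^*(X,O_-),\qquad\theta_+\in H^*(X,O_+).
\]
Let $z$ be a relative cycle of $(\R^n,\{f_->a\})$. For $R'>R$ put $D=\{\lvert\xi^-\rvert\leq2R,\ \lvert\xi^+\rvert\leq R'\}$, and consider the chain $y=z\times\{q=0\}\times D$.

If $R'$ is large enough, the boundary of $y$ lies in $O_-\cup\{S>a\}$. Indeed, take a point of this boundary outside $O_-$. If it lies over $\partial z$, then $S\geq f_->a$. Otherwise it has $\lvert\xi^+\rvert=R'$ and $\lvert\xi^-\rvert\leq R$, and $S>a$ because $z$ has compact support. The cap product $\theta_-\frown[y]$ is thus an element of $H_*(X,\{S>a\})$, and it vanishes by \eqref{eq:vanish}.

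Outside $O_+$ we have $S\leq f_+$, so $\{S>a\}\subset O_+\cup\{f_+>a\}$. Taking the cap product with $\theta_+$, we obtain
\[
	(\theta_+\smile\theta_-)\frown[y]=0\quad\text{in }H_*(X,\{f_+>a\}).
\]
We compute the left side in another way. Let $O=\{\lvert\xi^-\rvert>R\}\cup\{\lvert\xi^+\rvert>R\}$. Since $f_-\leq f_+$, the chain $y$ is already a cycle relative to $O\cup\{f_+>a\}$. The image of $\theta_+\smile\theta_-$ in $H^*(X,O)$ is the orientation class of the fiber $E$. By naturality, the cap product is the class of $z\times\{0\}\times\{0\}$. Projecting to $\R^n$, we find that $z$ vanishes in $H_*(\R^n,\{f_+>a\})$. As $z$ was arbitrary, this contradicts the hypothesis.
\end{proof}

\subsection{Linking in a rational direction}

The next statement is purely topological. It supplies the homotopy class of the trajectories. A tilde denotes the preimage in $\R^n$.

\begin{proposition}\label{prop:link}
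Let $U_0,\dots,U_n\subset\T^n$ be compact smooth submanifolds of codimension zero with boundary. Suppose that $U_0\neq\emptyset$, $U_n\neq\T^n$ and $U_j\subset\operatorname{int}U_{j+1}$ for all $j<n$. Then there are an index $j<n$, a primitive vector $\ell\in\Z^n$ and a number $b$ such that the map
\[
	H_*(\widetilde U_j)\longrightarrow H_*\bigl(V,\;V\cap\{\ell\cdot p<b\}\bigr),\qquad V=\operatorname{int}\widetilde U_{j+1},
\]
is non-zero.
\end{proposition}

\begin{proof}
Suppose that all these maps vanish. The group ring $A=\F_2[\Z^n]$ is Noetherian, and it acts on $H_*(\widetilde U_j)$ by translations. These modules are finitely generated, because $U_j$ has a finite triangulation. Let $I_j$ be the image of $H_*(\widetilde U_j)$ in $H_*(\widetilde U_{j+1})$. We reach a contradiction in three steps.

\begin{step}
Each $I_j$ is a finite set.
\end{step}

Fix a primitive $\ell$. Let $A_\ell\subset A$ be the Noetherian subring spanned by the elements $w\in\Z^n$ with $\ell\cdot w\leq0$. Choose $t\in\Z^n$ with $\ell\cdot t=-1$. Lift a triangulation of $U_{j+1}$, and let $K$ be the union of the closed simplices which meet $\{\ell\cdot p<0\}$. The simplicial chain complex of $K$ is finitely generated over $A_\ell$. Hence so is the image $J$ of $H_*(K)$ in $H_*(\widetilde U_{j+1})$.

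By our assumption, every element of $I_j$ is represented by a cycle in $\widetilde U_{j+1}\cap\{\ell\cdot p<-m\}$, for each $m\geq0$. Thus $I_j\subset\bigcap_mt^mJ$. By Krull's intersection theorem, $I_j$ is annihilated by an element
\[
	F_\ell\in1+tA_\ell .
\]

Suppose that $I_j$ is infinite. Then the finitely generated algebra $A/\Ann I_j$ is infinite, so it has a quotient which is a domain of Krull dimension one. The fraction field of this domain is a function field in one variable over $\F_2$. The image of some generator of $\Z^n$ in it is transcendental. So the field has a discrete valuation $\nu$ which is not identically zero on $\Z^n$. We can write $\nu(w)=-m\,\ell\cdot w$ for $w\in\Z^n$, with $m>0$ and $\ell$ primitive. The image of $F_\ell$ is then $1$ plus an element of positive valuation. It is non-zero, which contradicts $F_\ell\in\Ann I_j$.

\begin{step}
Let $Y_N$ be the cubical decomposition of $\R^n$ with vertex set $N\Z^n$. For each $j\leq n$ there are an integer $N\geq1$ and an $N\Z^n$-equivariant chain map $\Phi$, from the cellular chains of the $j$-skeleton of $Y_N$ to the singular chains of $\widetilde U_j$, which sends vertices to points.
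\end{step}

For $j=0$ we use the orbit of a point of $\widetilde U_0$. Suppose that $\Phi$ is given for some $j<n$. For every cellular $(j+1)$-chain $c$ of $Y_N$, the cycle $\Phi(\partial c)$ defines an element of $I_j$. This element depends linearly and equivariantly on $c$. By Step 1 there is a multiple $N'$ of $N$ such that $N'\Z^n$ acts trivially on $I_j$.

Regard the cells of $Y_{2N'}$ as chains of $Y_N$ by subdivision. A $(j+1)$-cube $c$ of $Y_{2N'}$ is the sum of $2^{j+1}$ translates, by elements of $N'\Z^n$, of one cube of $Y_{N'}$. These translates define the same element of $I_j$, and we work modulo $2$. Hence $\Phi(\partial c)$ bounds in $\widetilde U_{j+1}$. Choose a bounding chain for one cube in each $2N'\Z^n$-orbit and extend equivariantly. This completes the induction.

\begin{step}
The contradiction.
\end{step}

Take $j=n$, and compose $\Phi$ with the inclusion of $\widetilde U_n$ in $\R^n$. We get a chain map between two free resolutions of $\F_2$ over $\F_2[N\Z^n]$ which lifts the identity. It is a chain homotopy equivalence, so it induces an isomorphism of $H_n(\R^n/N\Z^n)=\F_2$. But the induced map factors through the homology of the proper subset $\widetilde U_n/N\Z^n$, so it is zero.
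\end{proof}

\subsection{Proof of Theorem \ref{thm:criterion}}

\begin{proof}
Let $G$ be a generating family for $\varphi$. Choose $\delta<\delta_1<\delta_2$ with $n\delta_2<\osc h$. After replacing $h$ by a slightly smaller smooth function, we may assume that $\osc h>n\delta_2$ and
\[
	h\leq c_--\eta,\qquad c_++\eta\leq h+\delta_1
\]
for some $\eta>0$. By Proposition \ref{prop:iterate} there is $r_0$ such that
\begin{equation}\label{eq:sandwich}
	G^{(r)}\succeq rh\quad\text{and}\quad G^{(r)}\preceq r(h+\delta_1)\qquad\text{for all }r\geq r_0 .
\end{equation}

By Sard's theorem we can choose $a_0$ so that the numbers $a_j=a_0-j\delta_2$, $0\leq j\leq n$, are regular values in $(\min h,\max h)$. Apply Proposition \ref{prop:link} to $U_j=\{h\geq a_j\}$. We obtain $j$, $\ell$, $b$ and a cycle $z$ in $\{h\geq a_j\}\subset\R^n$ which is non-zero in
\begin{equation}\label{eq:excision}
	H_*\bigl(V,\;V\cap\{\ell\cdot p<b\}\bigr)\cong H_*\bigl(W,\{\ell\cdot p<b\}\bigr).
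\end{equation}
Here $V=\{h>a_{j+1}\}$ and $W=V\cup\{\ell\cdot p<b\}$. Let $b'\geq b$ be the maximum of $\ell\cdot p$ on the support of $z$, and put
\[
	\varepsilon=\frac{\delta_2-\delta_1}{b'-b+1}.
\]

Let $r\geq r_0$ and $m$ be integers with $1\leq m\leq\varepsilon r$. We put
\[
	f_-=rh-m\ell\cdot p,\qquad f_+=f_-+r\delta_1,\qquad a=ra_j-mb'-1 .
\]
Then $z$ lies in $\{f_->a\}$. Moreover $\{f_+>a\}\subset W$, because outside $W$ we have
\[
	f_+\leq r(a_j-\delta_2+\delta_1)-mb\leq a .
\]

For $b''<b$ sufficiently negative, the half-space $P=\{\ell\cdot p<b''\}$ is contained in $\{f_->a\}$. Since $H_*(\R^n,P)=0$, we can write $z=\partial z'+z''$ with $z''$ a chain in $P$. Then $z'$ is a relative cycle of $(\R^n,\{f_->a\})$. The composition
\[
	H_*(\R^n,\{f_+>a\})\longrightarrow H_*(\R^n,W)\xrightarrow{\ \partial\ }H_{*-1}\bigl(W,\{\ell\cdot p<b\}\bigr)
\]
sends the class of $z'$ to the class of $z$, which is non-zero by \eqref{eq:excision}. Hence $z'$ is non-zero in $H_*(\R^n,\{f_+>a\})$.

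By \eqref{eq:sandwich} and Proposition \ref{prop:compare}, the function $G^{(r)}-m\ell\cdot p$ has a critical point. So there is a point $x$ with $\tilde\varphi^r(x)=x+(0,m\ell)$. Every rational number in $(0,\varepsilon)$ is of the form $m/r$ with $r\geq r_0$. Therefore $\varphi$ twists, with $\alpha=(0,\ell)$.
\end{proof}

\section{Rotation sets}\label{sec:rot}

\subsection{Choice of a Lagrangian fibration}

Theorem \ref{thm:criterion} can be applied in any symplectic basis of $\Z^{2n}$. We choose one in which the rotation set is as thin as possible in the $p$-directions.

\begin{lemma}\label{lem:siegel}
There is a constant $K_n$ with the following property. For every non-empty compact set $K\subset\R^{2n}$,
\[
	\inf_{T\in\Sp(2n,\Z)}\ \max_{x\in K}\lvert\mathrm{pr}(Tx)\rvert_\infty\leq K_n\sqrt{2n\sigma},\qquad\text{where }\sigma=\max_{K\times K}\omega .
\]
\end{lemma}

\begin{proof}
Call a Euclidean norm \emph{compatible} if it has the form $\omega(x,Jx)^{1/2}$ for an $\omega$-compatible complex structure $J$. For such a norm $\lvert\omega(x,y)\rvert\leq\lvert x\rvert\lvert y\rvert$.

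We first show that, for any compatible norm, a unimodular symplectic lattice of rank $2n$ has a symplectic basis $e_1,\dots,e_n,f_1,\dots,f_n$ with $\lvert e_i\rvert\leq K_n$ for all $i$. The lattice has covolume one. So Minkowski's theorem gives a primitive vector $e_1$ whose length is bounded in terms of $n$. Write the lattice as an $\omega$-orthogonal sum $\langle e_1,f_1\rangle\oplus\Gamma$. The orthogonal projection onto the complex hyperplane $\{e_1,Je_1\}^\perp$ moves the vectors of $\Gamma$ by multiples of $e_1$. It maps $\Gamma$ to a unimodular symplectic lattice in this hyperplane. By induction that lattice has a symplectic basis with short vectors $\bar e_2,\dots,\bar e_n$. Lift them to $\Gamma$ and add integer multiples of $e_1$, so that
\[
	\lvert e_i\rvert\leq\lvert\bar e_i\rvert+\lvert e_1\rvert/2 .
\]
The vectors $e_1,\dots,e_n$ form a basis of a primitive Lagrangian sublattice. Hence they extend to a symplectic basis.

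Now let $\sigma'>\sigma$. A small neighborhood of the convex hull of $K\cup(-K)$ is a symmetric convex body $K'$ with $\omega\leq\sigma'$ on $K'\times K'$. By John's theorem there is an ellipsoid $\mathcal E$ with $\mathcal E\subset K'\subset\sqrt{2n}\,\mathcal E$. In suitable linear symplectic coordinates,
\[
	\mathcal E=\Bigl\{\,\sum_i(x_i^2+y_i^2)/r_i^2\leq1\,\Bigr\},
\]
and then $r_i^2\leq\sigma'$ for all $i$. Thus $K$ lies in the ball of radius $\sqrt{2n\sigma'}$ for some compatible norm. Take a symplectic basis of $\Z^{2n}$ as above for this norm. Let $T\in\Sp(2n,\Z)$ send $e_i$ to $\partial/\partial q_i$. The $i$-th component of $\mathrm{pr}(Tx)$ is $\omega(x,e_i)$, and for $x\in K$ its absolute value is at most $K_n\sqrt{2n\sigma'}$. Letting $\sigma'\to\sigma$ proves the lemma.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

\begin{proof}
Suppose that $\varphi$ does not twist. Then no iterate $\psi=\varphi^k$ twists. Let $G$ be a generating family for $\psi$, and put $\delta=\max(c_+-c_-)$. Theorem \ref{thm:criterion} with $h=c_-$ shows that
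\[
	\osc c_-\leq n\delta .
\]
By Proposition \ref{prop:iterate}, for every $\eta>0$ and all large $r$ we have
\[
	\gamma(\psi^r)=c_+(G^{(r)})-c_-(G^{(r)})\leq r(\max c_+-\min c_-+2\eta).
\]
Together with \eqref{eq:displacement}, this gives
\[
	k\,\bar\gamma(\varphi)\leq\max c_+-\min c_-\leq(n+1)\delta\leq(n+1)V_n\max_x\bigl\lvert\mathrm{pr}\bigl(\tilde\varphi^k(x)-x\bigr)\bigr\rvert_\infty .
\]
Divide by $k$ and let $k\to\infty$. Any limit of vectors $(\tilde\varphi^k(x_k)-x_k)/k$ belongs to $\Rot(\varphi)$, since a subsequence of the corresponding orbit averages converges to an invariant measure. Hence
\begin{equation}\label{eq:width}
	\bar\gamma(\varphi)\leq(n+1)V_n\max_{\rho\in\Rot(\varphi)}\lvert\mathrm{pr}(\rho)\rvert_\infty .
\end{equation}

For $T\in\Sp(2n,\Z)$ the map $T\varphi T^{-1}$ does not twist either. It has the same $\bar\gamma$ as $\varphi$, and its rotation set is $T\Rot(\varphi)$. Applying \eqref{eq:width} to these conjugates and using Lemma \ref{lem:siegel}, we conclude that
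\[
	\bar\gamma(\varphi)\leq(n+1)V_nK_n\sqrt{2n\,\sigma(\varphi)} .
\]
So the theorem holds with $C_n=2n(n+1)^2V_n^2K_n^2$.
\end{proof}

\subsection{Proofs of the corollaries}

\begin{proof}[Proof of Corollary \ref{cor:lag}]
Affine Lagrangian subtori are heavy in the sense of Entov and Polterovich \cite{EP}; see also \cite[Section 3]{Ka}. This means that the homogenized spectral invariant $\zeta$ of the fundamental class satisfies $\zeta(F)\geq\inf_{S^1\times L}F$ for every Hamiltonian $F$, and likewise for $L'$. The inverse of $\varphi$ is generated by $\bar H(t,x)=-H(1-t,x)$. Therefore
\[
	\bar\gamma(\varphi)=\zeta(H)+\zeta(\bar H)\geq\inf_{S^1\times L}H-\sup_{S^1\times L'}H,
\]
and Theorem \ref{thm:main} applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:hyp}]
Suppose that there is an open interval $I\subset(-1,1)$ such that no slice with $s\in I$ has a closed characteristic. Choose a smooth function $f$ with compact support in $I$, with maximum $1$, and with no critical values other than $0$ and $1$. Let $F=f(s)$, extended by zero. All periodic trajectories of $F$ are constant.

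The critical values of a generating family for $\varphi_F^t$ built from short steps are therefore $0$ and $t$. So $\gamma(\varphi_F^t)\in\{0,t\}$ for $t>0$. For small $t$ we have $\gamma(\varphi_F^t)=t$ by \eqref{eq:short}. By continuity the same holds for all $t>0$, and $\bar\gamma(\varphi_F^1)=1$.

Averaging a $\varphi_F^1$-invariant measure along the flow does not change its rotation vector. Each ergodic measure of the flow is supported at a fixed point or on one slice. Hence $\Rot(\varphi_F^1)$ lies in the given isotropic subspace. Theorem \ref{thm:main} now produces a non-contractible periodic trajectory of $F$, a contradiction.

A stable hypersurface has a tubular neighborhood in which the projection to $\Sigma$ identifies the characteristic foliations of all slices. Their asymptotic cycles then span the same subspace, and the second assertion follows from the first.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:near}]
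Choose $d$ with $\max\lvert H-h\rvert<d<(\osc h)/2n$, and divide $[0,1]$ into $N$ equal intervals. For large $N$, by \eqref{eq:short}, the generating functions $G_i$ of the $N$ steps satisfy
\[
	\lvert G_i-h/N\rvert\leq d'/N
\]
for some $d'<d$. By Lemma \ref{lem:comp} their composite $G$ satisfies $G\succeq h-d$ and $G\preceq h+d$. Restricting to the tori $L_p$, we get
\[
	h-d\leq c_-\leq c_+\leq h+d .
\]
Theorem \ref{thm:criterion} applies to $h-d$ with $\delta=2d$.
\end{proof}

\begin{thebibliography}{BSWX}
\bibitem[BSWX]{BSWX} S. Bai, E. Shelukhin, N. Wilkins and G. Xu,
	{\it Quantum Steenrod powers and Hamiltonian maps},
	arXiv:2607.25960 (2026).
\bibitem[BS]{BS} R. Bieri and R. Strebel,
	{\it Valuations and finitely presented metabelian groups},
	Proc.\ London Math.\ Soc.\ (3) \textbf{41} (1980), 439--464.
\bibitem[BPS]{BPS} P. Biran, L. Polterovich and D. Salamon,
	{\it Propagation in Hamiltonian dynamics and relative symplectic homology},
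	Duke Math.\ J. \textbf{119} (2003), 65--118.
\bibitem[Ch]{Ch} M. Chaperon,
	{\it Une id\'ee du type ``g\'eod\'esiques bris\'ees'' pour les syst\`emes hamiltoniens},
	C. R. Acad.\ Sci.\ Paris S\'er.\ I \textbf{298} (1984), 293--296.
\bibitem[EP]{EP} M. Entov and L. Polterovich,
	{\it Rigid subsets of symplectic manifolds},
	Compos.\ Math.\ \textbf{145} (2009), 773--826.
\bibitem[Fr]{Fr} J. Franks,
	{\it Realizing rotation vectors for torus homeomorphisms},
	Trans.\ Amer.\ Math.\ Soc.\ \textbf{311} (1989), 107--115.
\bibitem[GL]{GL} D. Gatien and F. Lalonde,
	{\it Holomorphic cylinders with Lagrangian boundaries and Hamiltonian dynamics},
	Duke Math.\ J. \textbf{102} (2000), 485--511.
\bibitem[GV]{GV} S. Guillermou and N. Vichery,
	{\it Viterbo's spectral bound conjecture for homogeneous spaces},
	arXiv:2203.13700 (2022).
\bibitem[He]{He} M. Herman,
	{\it Exemples de flots hamiltoniens dont aucune perturbation en topologie $C^\infty$ n'a d'orbites p\'eriodiques sur un ouvert de surfaces d'\'energies},
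	C. R. Acad.\ Sci.\ Paris S\'er.\ I \textbf{312} (1991), 989--994.
\bibitem[HZ]{HZ} H. Hofer and E. Zehnder,
	{\it Symplectic invariants and Hamiltonian dynamics},
	Birkh\"auser, Basel, 1994.
\bibitem[Is]{Is} H. Ishiguro,
	{\it Non-contractible orbits for Hamiltonian functions on Riemann surfaces},
	arXiv:1612.07062 (2016).
\bibitem[Ka]{Ka} M. Kawasaki,
	{\it Heavy subsets and non-contractible trajectories},
	arXiv:1606.01964 (2016).
\bibitem[KO]{KO} M. Kawasaki and R. Orita,
	{\it Computation of annular capacity by Hamiltonian Floer theory of non-contractible periodic trajectories},
	arXiv:1703.01730 (2017).
\bibitem[KS]{KS} A. Kislev and E. Shelukhin,
	{\it Bounds on spectral norms and barcodes},
	Geom.\ Topol.\ \textbf{25} (2021), 3257--3350.
\bibitem[LT]{LT} P. Le Calvez and F. A. Tal,
	{\it Forcing theory for transverse trajectories of surface homeomorphisms},
	Invent.\ Math.\ \textbf{212} (2018), 619--729.
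\bibitem[MO]{MO} D. Milinkovi\'c and Y.-G. Oh,
	{\it Floer homology as the stable Morse homology},
	J. Korean Math.\ Soc.\ \textbf{34} (1997), 1065--1087.
\bibitem[Or]{Or} R. Orita,
	{\it Non-contractible periodic orbits in Hamiltonian dynamics on tori},
	Bull.\ Lond.\ Math.\ Soc.\ \textbf{49} (2017), 571--580.
\bibitem[Po]{Po} L. Polterovich,
	{\it Symplectic intersections and invariant measures},
	Ann.\ Math.\ Qu\'e.\ \textbf{38} (2014), 81--93.
\bibitem[Sc]{Sc} M. Schwarz,
	{\it On the action spectrum for closed symplectically aspherical manifolds},
	Pacific J. Math.\ \textbf{193} (2000), 419--461.
\bibitem[Sh]{Sh} E. Shelukhin,
	{\it Symplectic cohomology and a conjecture of Viterbo},
	Geom.\ Funct.\ Anal.\ \textbf{32} (2022), 1514--1543.
\bibitem[Su]{Su} Y. Sugimoto,
	{\it On the Hofer--Zehnder conjecture for non-contractible periodic orbits in Hamiltonian dynamics},
	arXiv:2102.05273 (2021).
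\bibitem[Th]{Th} D. Th\'eret,
	{\it A complete proof of Viterbo's uniqueness theorem on generating functions},
	Topology Appl.\ \textbf{96} (1999), 249--266.
\bibitem[Vi1]{Vi1} C. Viterbo,
	{\it Symplectic topology as the geometry of generating functions},
	Math.\ Ann.\ \textbf{292} (1992), 685--710.
\bibitem[Vi2]{Vi2} C. Viterbo,
	{\it Symplectic homogenization},
	J. \'Ec.\ polytech.\ Math.\ \textbf{10} (2023), 67--140.
\bibitem[Xu]{Xu} J. Xue,
	{\it Existence of noncontractible periodic orbits of Hamiltonian system separating two Lagrangian tori on $T^*\T^n$ with application to non convex Hamiltonian systems},
	arXiv:1408.5193 (2014).
\bibitem[Ze]{Ze} E. Zehnder,
	{\it Remarks on periodic solutions on hypersurfaces},
	in Periodic solutions of Hamiltonian systems and related topics, Reidel, Dordrecht, 1987, 267--279.
\end{thebibliography}

\end{document}
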